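\documentclass[reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\loc}{\mathrm{loc}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Nonlinear stability and formation of sonic black holes for the Gross--Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A sonic black hole is a stationary flow of a condensate past an obstacle that is subsonic upstream and supersonic downstream. Modulation theory and numerical simulations predict that such flows are attractors, a property called the no-hair property. We prove it for the one-dimensional Gross--Pitaevskii equation with constant coupling and for flows whose density decreases along the stream. These include the waterfall and delta-peak flows of the physics literature. Perturbations in $H^1$ may be arbitrarily large. The plane waves at infinity may also be changed, so that the flow must expel weak dispersive shocks or rarefaction waves of any strength. In particular, a condensate at rest that is released into vacuum over a step or through a point barrier converges locally to an explicit black hole. The proof combines a monotone relative energy with a lower bound for the energy that leaves the obstacle. That bound comes from the temporal half of the Lax pair on the two half-lines where the equation is integrable.
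\end{abstract}
\maketitle

\section{Introduction}
We study the Cauchy problem for the Gross--Pitaevskii equation
\begin{equation}\label{eq:GP}
\ii q_t+q_{xx}-2|q|^2q=V(x)q,\qquad x,t\in\R.
\end{equation}
Here $V=W+\Lambda\delta$, where $\delta$ is the Dirac mass at the origin, $\Lambda\ge0$, and $W$ is a bounded real function equal to constants $V_-$ for $x<-\ell<0$ and $V_+$ for $x>0$. The initial data approach plane waves:
\begin{equation}\label{eq:data}
q(\cdot,0)\in H^1_\loc(\R),\qquad q(x,0)-\tilde A_\pm e^{\ii(\tilde u_\pm x+\tilde\theta_\pm)}\in H^1(\R_\pm),
\end{equation}
with $\tilde A_\pm\ge0$ and $\tilde u_\pm,\tilde\theta_\pm\in\R$. We call $(\tilde A_\pm,\tilde u_\pm)$ the \emph{far field}. This problem has a unique global solution (Proposition~\ref{prop:cauchy}).

A stationary flow is a solution
\begin{equation}\label{eq:Q}
Q(x,t)=A(x)e^{\ii(\theta(x)-\mu t)},\qquad \rho:=A^2,\qquad u:=\theta',\qquad \rho u=j>0,
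\end{equation}
with $j$ constant. Its velocity is $2u$ and its sound speed is $2A$. It is a \emph{sonic black hole} if $(A,u)$ has limits $(A_\pm,u_\pm)$ at $\pm\infty$ with $u_-<A_-$ and $u_+>A_+$. Long sound waves then cannot return from the downstream region. Such flows were proposed as laboratory models of event horizons \cite{Unruh,Garay}, and they are the background of experiments on analogue Hawking radiation \cite{Steinhauer}. The two standard examples \cite{LRCP} are the \emph{waterfall} and \emph{delta-peak} flows, which correspond respectively to
\begin{equation}\label{eq:standard}
V=-V_0\mathbf 1_{x>0}\quad(V_0>0)\qquad\text{and}\qquad V=\Lambda\delta\quad(\Lambda>0).
\end{equation}

For each of these potentials the black holes form a one-parameter family, while a far field has four parameters. It is therefore not clear that they can appear without fine tuning. Larr\'e, Recati, Carusotto and Pavloff \cite[\S II.C]{LRCP} raised this question and conjectured that the waterfall is stable and can be reached dynamically. Michel, Parentani and Zegers \cite{MP,MPZ} predicted more generally that black hole flows attract nearby solutions by emitting three nonlinear waves. Our purpose is to prove these predictions for \eqref{eq:GP}.

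There are three difficulties. The conserved energy is indefinite at a supersonic flow, with infinitely many negative directions. The potential breaks the Lax pair, so there is no inverse-scattering transform on the line. Finally, a change of far field is a perturbation of infinite energy, and it can produce a growing region of oscillations.

\subsection{Characteristics and relative energy}
If dispersion is neglected and $V$ is constant, the Riemann invariants
\[
\alpha=\tfrac12u+A,\qquad \beta=\tfrac12u-A
\]
travel with speeds $2(u+A)$ and $2(u-A)$. We write $\alpha_\pm,\beta_\pm$ for their limits on $Q$, and $\tilde\alpha_\pm,\tilde\beta_\pm$ for their values on the far field. For a black hole, only $\alpha_-$ travels toward the obstacle. The final state should therefore be selected by the condition $\alpha_-=\tilde\alpha_-$. Each of the other three mismatches should leave as a rarefaction wave if the invariant increases with $x$, and as a dispersive shock if it decreases.

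We measure the distance from $q$ to $Q$ by
\begin{equation}\label{eq:e}
w:=\frac qQ,\qquad e:=\rho|w_x|^2+\rho^2(|w|^2-1)^2,\qquad D(t):=\int_\R u'(x)e(x,t)\,dx.
\end{equation}
The density $e$ is not conserved. When the flow accelerates, it is destroyed at a rate of at least $2D$. Our main task is to show that the two outer half-lines cannot replenish it.

\subsection{Main results and plan of the paper}
Throughout, $Q$ is a sonic black hole whose density is strictly decreasing for $x<0$ and constant for $x>0$. The precise hypothesis is Assumption~\ref{ass} in \S\ref{sec:class}. Radiation escapes to infinity and the equation is invariant under constant phase rotations, so we use the following notion of convergence.

\begin{definition}
A solution $q$ \emph{converges locally to} $Q$ if there is a real function $\gamma(t)$ such that, for every $K>0$,
\[
\sup_{t\le s\le t+1}\|q(s)-e^{\ii\gamma(t)}Q(s)\|_{L^2(-K,K)}+\int_t^{t+1}\|q(s)-e^{\ii\gamma(t)}Q(s)\|^2_{H^1(-K,K)}\,ds\to0,\qquad t\to+\infty.
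\]
\end{definition}

We first keep the far field fixed. The phases $\tilde\theta_\pm$ are always arbitrary.

\begin{theorem}[global stability]\label{thm:stability}
Let $q$ solve \eqref{eq:GP}--\eqref{eq:data} with $(\tilde A_\pm,\tilde u_\pm)=(A_\pm,u_\pm)$, and let $E(t):=\int_\R e\,dx$. Then
\[
E(t)+2\int_0^tD(s)\,ds\le E(0),\qquad \big\||q(t)|-A\big\|_{L^\infty(\R)}\le CE(0)^{1/2},\qquad t\ge0,
\]
where $C$ depends only on $Q$. Moreover $q$ converges locally to $Q$, and $q(t)-e^{\ii\gamma(t)}Q(t)\to0$ uniformly on compact sets.
\end{theorem}

The main theorem allows the three outgoing invariants to change.

\begin{theorem}[no-hair property]\label{thm:nohair}
There is $\eps>0$, depending only on $Q$, with the following property. Suppose that the upstream far field satisfies $\tilde\alpha_-=\alpha_-$ and $\tilde\beta_-<\beta_-+\eps$, and that the downstream far field satisfies one of the conditions
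\begin{itemize}
\item[(i)] $|\tilde\alpha_+-\alpha_+|<\eps$ and $|\tilde\beta_+-\beta_+|<\eps$;
\item[(ii)] $\beta_+\le\tilde\beta_+<\alpha_+\le\tilde\alpha_+$;
\item[(iii)] $\tilde A_+=0$.
\end{itemize}
Then every solution of \eqref{eq:GP}--\eqref{eq:data} satisfies $\int_0^\infty D(t)\,dt<\infty$ and converges locally to $Q$.
\end{theorem}

Note that $\eps$ does not depend on the $H^1$ norms in \eqref{eq:data}, which can be as large as one likes. The estimates near the obstacle are in \S\ref{sec:class}, the spectral theory on the half-lines is in \S\ref{sec:half}, and both theorems are proved in \S\ref{sec:long}.

For each potential in \eqref{eq:standard} and each $a>0$, we construct in \S\ref{sec:flows} a black hole $Q_a$ with $\alpha_-=a$. The next statement shows that no tuning of the far field is needed.

\begin{corollary}[an open set of far fields]\label{cor:open}
Let $V$ be as in \eqref{eq:standard}, and let $a>0$. The far field of $Q_a$ has a neighborhood in $\R^4$ such that every solution of \eqref{eq:GP}--\eqref{eq:data} with far field in that neighborhood converges locally to $Q_{\tilde\alpha_-}$.
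\end{corollary}

A horizon also forms from data that need not carry any current.

\begin{corollary}[formation from rest]\label{cor:formation}
Let $V$ be as in \eqref{eq:standard}, and let $a>0$. If $q(\cdot,0)\in H^1_\loc(\R)$, $q(\cdot,0)-a\in H^1(\R_-)$ and $q(\cdot,0)\in H^1(\R_+)$, then $q$ converges locally to $Q_a$.
\end{corollary}

\subsection{Related work}
The closest work is \cite{MPZ}. It finds decay of linear perturbations by a mode expansion, and treats the nonlinear problem by Whitham theory and simulations. That paper allows a variable coupling constant, which we do not; see Remark~\ref{rem:scope}. Linear stability of sonic horizons is also studied in \cite{BCGJ}. Their formation is studied by modulation theory or numerically in \cite{KP,dN}. We know of no earlier proof of nonlinear stability of a transonic flow of \eqref{eq:GP}, even for small localized perturbations.

Rigorous results exist for neighboring problems. Dark solitons are asymptotically stable when $V=0$ \cite{BGS}, and the stability of black solitons at a point defect is analyzed in \cite{ILR}. Both settings are subsonic at infinity. For $V=0$ the waves produced by a step in the far field are described by Riemann--Hilbert methods \cite{Jenkins,WY}, which use integrability on the whole line. Without dispersion, small perturbations of transonic flows in a finite nozzle are treated in \cite{OS}.

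Several of our tools are borrowed. Division by a stationary solution is the device of \cite{LM}. The relative energy method is due to Dafermos and DiPerna \cite{Dafermos,DiPerna}. Proposition~\ref{prop:rare} adapts its use for rarefaction waves with vacuum \cite{CC} and for the Gross--Pitaevskii equation \cite{LZ}. Encoding boundary values in the temporal half of the Lax pair is the basis of the unified transform \cite{FIS}. From Miller and Qin \cite{MQ} we take the factored form of that equation for a plane wave, and the sign condition on the characteristic speeds at the boundary. The trace formulas are those of Zakharov and Shabat \cite{FT}. Their use as a priori inequalities follows \cite{DK}, and versions localized in the spectrum appear in \cite{Killip}. Lemma~\ref{lem:exp} belongs to the theory of $J$-expansive matrices \cite{Potapov}. The main new step is Proposition~\ref{prop:weak}, which controls the energy flux in the presence of dispersive shocks without describing them.

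\section{A Class of Transonic Flows}\label{sec:class}
\subsection{Description of the flows}\label{sec:flows}
\begin{assumption}\label{ass}
The function \eqref{eq:Q} solves \eqref{eq:GP}, and $A$ is positive, bounded and Lipschitz. Moreover:
\begin{itemize}
\item $A'(x)<0$ for $x<0$, and $A(x)=A_+$ for $x\ge0$;
\item $u_-<A_-$ and $u_+>A_+$.
\end{itemize}
\end{assumption}

The profile satisfies $A''=j^2A^{-3}+2A^3+(V-\mu)A$. Hence $u'$ is continuous and positive for $x<0$, and $\mu=u_\pm^2+2A_\pm^2+V_\pm$. For $x<-\ell$ the profile equation is autonomous, and the derivative of its right side at $A_-$ is $4(A_-^2-u_-^2)>0$. Its first integral shows that $A_--A$ and $|A'|$ are comparable and decay exponentially. In particular,
\begin{equation}\label{eq:tail}
|A'|+|A-A_-|+|u-u_-|\le Cu',\qquad x<-\ell.
\end{equation}
We are free to increase $\ell$. It will be fixed in Lemma~\ref{lem:step}.

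For the potentials \eqref{eq:standard}, the upstream profile is part of a dark soliton \cite{LRCP}:
\[
\rho(x)=A_-^2-(A_-^2-u_-^2)\operatorname{sech}^2\Big(\sqrt{A_-^2-u_-^2}\,(x-x_1)\Big),\qquad x\le0\le x_1.
\]
The matching conditions are $\rho(0)=A_+^2$, $\rho'(0-)=-2\Lambda A_+^2$, and the equality of $j$ and of $\mu$ on the two sides. For the waterfall they are solved by $x_1=0$ and
\[
A_-=\frac{\sqrt{V_0}\,M}{1-M^2},\qquad u_-=A_+=MA_-,\qquad u_+=\frac{A_-}M,\qquad 0<M<1.
\]
For the delta peak they are solved by
\[
A_-^2=\frac{\Lambda^2\lambda(\lambda+1)}{(\lambda-1)^3},\qquad u_-^2=\frac{2\Lambda^2}{(\lambda-1)^3},\qquad A_+^2=\frac{A_-^2}\lambda,\qquad u_+=\lambda u_-,\qquad\lambda>1.
\]
Both families satisfy Assumption~\ref{ass}. In each, $\alpha_-$ is a continuous, strictly monotone function of the parameter with range $(0,\infty)$. This defines $Q_a$.

\subsection{The energy identity}
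Let $q^\infty$ be the sum of the two plane waves
\[
\tilde A_\pm\exp\big(\ii[\tilde u_\pm x-(\tilde u_\pm^2+2\tilde A_\pm^2+V_\pm)t+\tilde\theta_\pm]\big),
\]
multiplied by smooth cutoffs that equal $1$ near $\pm\infty$ and are supported in $x>0$ and $x<-\ell$ respectively. Put $z:=q-q^\infty$. Let $\mathcal H=-\partial_x^2+V$, which is self-adjoint with form domain $H^1(\R)$.

From now on, $c$ and $C$ denote positive constants that depend only on $Q$, unless stated otherwise. Constants $C_0$ may also depend on the far field, on $\eps$, and on an upper bound for $\|z(0)\|_{H^1}$. No constant depends on time.

\begin{proposition}\label{prop:cauchy}
Problem \eqref{eq:GP}--\eqref{eq:data} has a unique solution with $z\in C(\R;H^1)$. It depends continuously on $z(0)$ on bounded time intervals, and $D(t)\le C_0e^{C_0|t|}$. If $z(0)$ is in the domain of $\mathcal H$, then $z_t,\mathcal Hz\in L^\infty_\loc(\R;L^2)$.
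\end{proposition}

The proof is in Appendix~\ref{app:cauchy}. We call solutions of the last kind \emph{regular}. Their data are dense in $H^1$. For a regular solution, the jumps of $q_x$ and $Q_x$ at the origin cancel in $w_x$. Thus $w$ and $w_x$ are continuous, $w_t$ and $w_{xx}$ are locally in $L^\infty_tL^2_x$, and
\begin{equation}\label{eq:w}
\ii w_t+w_{xx}=F:=2\rho(|w|^2-1)w-\Big(\frac{\rho'}\rho+2\ii u\Big)w_x.
\end{equation}
Also $z,z_x\to0$ as $|x|\to\infty$, locally uniformly in $t$.

\begin{lemma}\label{lem:energy}
For a regular solution, set $\dot w:=w_t+2uw_x$ and $f:=2ue-2\rho\Re(\bar w_x\dot w)$. Then, in the sense of distributions,
\begin{equation}\label{eq:energy}
e_t+f_x=-u'\big[4\rho|w_x|^2+2\rho^2(|w|^2-1)^2\big]\le-2u'e.
\end{equation}
\end{lemma}
\begin{proof}
Use the mass coordinate $\xi=\int_0^x\rho$. Then $\dot w=(\partial_t+2j\partial_\xi)w$, and \eqref{eq:w} reads
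\[
\ii\dot w=-(\rho^2w_\xi)_\xi+2\rho(|w|^2-1)w.
\]
Multiply by $2\overline{\dot w}$ and take real parts. Since $e/\rho=\rho^2|w_\xi|^2+\rho(|w|^2-1)^2$, we get
\[
(\partial_t+2j\partial_\xi)\frac e\rho=2\partial_\xi\big(\rho^2\Re(\bar w_\xi\dot w)\big)+2j\rho_\xi\big[2\rho|w_\xi|^2+(|w|^2-1)^2\big].
\]
The product rules used here hold for smooth $w$, and extend by density to $w$ locally in $H^1_tL^2_x\cap L^2_tH^2_x$. Now multiply by $\rho$ and use $j\rho'=-\rho^2u'$.
\end{proof}

\subsection{Estimates near the obstacle}
The weight $u'$ vanishes downstream, and it may vanish as $x\uparrow0$. Nevertheless $D$ controls the solution on every compact set. For a compact time interval $I$, write
\[
I^s:=\{t:\operatorname{dist}(t,I)\le s\},\qquad B(I):=1+\int_{I^1}D(t)\,dt.
\]

\begin{lemma}\label{lem:local}
Every regular solution satisfies
\[
\sup_{t\in I^{1/2}}\int_{-K}^K|w|^2\,dx+\int_{I^{1/2}}\int_{-K}^K\big(|w_x|^2+|w|^4\big)\,dx\,dt\le CB(I),
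\]
where $C$ depends only on $Q$, $K$, and an upper bound for $|I|$.
\end{lemma}

\begin{lemma}\label{lem:compact}
Let $q_m$ be regular solutions with $\int_{I^1}D_m\to0$. Along a subsequence, $w_m$ converges in $C(I;L^2(-K,K))$ and in $L^2(I;C[-K,K])$ for every $K$. The limit equals a constant $e^{\ii\gamma}$ for $x\le0$. For each $x_0\le0$, we have $\partial_xw_m(x_0,\cdot)\to0$ weakly in $L^2(I)$.

If the limit equals $e^{\ii\gamma}$ for all $x$, then $\partial_xw_m\to0$ in $L^2((-K,K)\times J)$ for every $K$ and every interval $J$ with $J^1\subset I$.
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:local}.

\section{Formulation of the Half-Line Problems}\label{sec:half}
In this section $q$ is regular. To treat the two sides of the obstacle together, we define for $x\ge0$
\[
\begin{aligned}
r(x,t)&:=q(x,t)e^{\ii(\mu t-u_+x)},&(H,U)&:=(A_+,u_+)&&\text{downstream},\\
r(x,t)&:=q(-\ell-x,t)e^{\ii(\mu t+u_-x)},&(H,U)&:=(A_-,-u_-)&&\text{upstream}.
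\end{aligned}
\]
In both cases
\begin{equation}\label{eq:r}
\ii(r_t+2Ur_x)+r_{xx}=2(|r|^2-H^2)r,\qquad x>0.
\end{equation}
As $x\to\infty$, $r$ approaches the plane wave $\tilde He^{\ii\vartheta}$, where
\[
\tilde H:=\tilde A_\pm,\quad\nu:=\pm(\tilde u_\pm-u_\pm),\quad\sigma:=\nu^2+2(\tilde H^2-H^2),\quad\vartheta:=\nu(x-2Ut)-\sigma t+\text{const}.
\]
The energy densities relative to the two plane waves are
\[
e^0[r]:=|r_x|^2+(|r|^2-H^2)^2,\qquad\tilde e[r]:=|r_x-\ii\nu r|^2+(|r|^2-\tilde H^2)^2.
\]
We have $\int_0^\infty\tilde e[r(\cdot,0)]\,dx\le C_0$, whereas $e^0$ need not be integrable.

Fix $T>0$. Limits $X\to\infty$ will be taken along a sequence of Lebesgue points on which $z_t$ and $z_{xx}$, evaluated at $X$ and at $-\ell-X$, tend to zero in $L^2(0,T)$. The outward fluxes $f(X,\cdot)$ and $-f(-\ell-X,\cdot)$ then converge in $L^1(0,T)$ to the respective values of
\begin{equation}\label{eq:finf}
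f_\infty:=2U\big[\nu^2\tilde H^2+(\tilde H^2-H^2)^2\big]+2\nu\sigma\tilde H^2.
\end{equation}
Define the \emph{outflow} into a half-line by
\[
\mathcal F(T):=Tf_\infty+\liminf_{X\to\infty}\int_0^X\big(e^0[r(\cdot,T)]-e^0[r(\cdot,0)]\big)\,dx.
\]
Downstream, $e=e^0$. Upstream, \eqref{eq:tail} gives $|e-e^0|\le Cu'(1+|w|^2+|w||w_x|)$ at corresponding points. By H\"older's inequality the integral of this bound is at most $C(1+D)^{3/4}$. Integrate \eqref{eq:energy} over $[-\ell-X,X]\times[0,T]$, and discard the energy on $[-\ell,0]$ at time $T$. This yields
\begin{equation}\label{eq:balance}
2\int_0^TD\,dt+\mathcal F_+(T)+\mathcal F_-(T)\le C_0+C(1+D(T))^{3/4},
\end{equation}
where $\mathcal F_\pm$ are the two outflows. We therefore need lower bounds for $\mathcal F$.

\subsection{Transfer matrices}
Equation \eqref{eq:r} is the compatibility condition for $\psi_x=\mathbf L\psi$ and $\psi_t=\mathbf B\psi$, where
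\begin{equation}\label{eq:lax}
\mathbf L:=\begin{bmatrix}-\ii k&r\\ \bar r&\ii k\end{bmatrix},\qquad
\mathbf B:=2(k-U)\mathbf L+\ii\begin{bmatrix}H^2-|r|^2&r_x\\-\bar r_x&|r|^2-H^2\end{bmatrix}.
\end{equation}
Write $y:=\Im k$, and let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. For $v\in\mathbb C^2$ put $[v]:=|v_2|^2-|v_1|^2$. A \emph{transfer matrix} is an entire function $\mathbf M(k)$ with $\det\mathbf M=1$ and $\mathbf M(k)=\sigma_1\overline{\mathbf M(\bar k)}\sigma_1$. The propagators of both Lax equations are transfer matrices. For real $k$, a transfer matrix preserves $[\,\cdot\,]$. We call a matrix \emph{expansive} if $[\mathbf Mv]\ge[v]$ for all $v$. Products of expansive matrices are expansive.

\begin{lemma}\label{lem:exp}
If $\mathbf M$ is expansive and $\det\mathbf M=1$, then $|M_{22}|\ge1$, no entry has larger modulus than $M_{22}$, and
\begin{equation}\label{eq:cone}
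\tfrac12|M_{22}|\,[v]/|v|\le|\mathbf Mv|\le2|M_{22}||v|,\qquad v\ne0.
\end{equation}
If a transfer matrix is expansive on an upper half-disc centered on $\R$, then $h=\log|M_{22}|$ is harmonic there, and $h\ge0$ and $h_y\ge0$ on the diameter.
\end{lemma}
\begin{proof}
Test expansivity on $(0,1)^{\mathsf T}$ and on $(M_{22},-M_{21})^{\mathsf T}$. This shows that $|M_{12}|^2$ and $|M_{21}|^2$ are at most $|M_{22}|^2-1$. Then $M_{11}M_{22}=1+M_{12}M_{21}$ gives $|M_{11}|\le|M_{22}|$. For \eqref{eq:cone}, use $|(\mathbf Mv)_2|\ge|M_{22}|(|v_2|-|v_1|)$. Finally, $|M_{22}(\bar k)|=|M_{11}(k)|\le|M_{22}(k)|$ for $y\ge0$, so $h_y\ge0$ at $y=0$.
\end{proof}

Solutions of the spatial equation satisfy $\partial_x[\psi]=-2y|\psi|^2$. Hence the matrix that carries $\psi$ from the right end of an interval to its left end is expansive for $y\ge0$. We call it the \emph{spatial transfer matrix} of $r$ on that interval.

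For $y>0$ the spatial equation has a nonzero solution in $L^2(\R_+)$, unique up to a factor \cite[\S2]{CG}. Take such a solution at one time and evolve it by $\psi_t=\mathbf B\psi$. By compatibility it continues to solve the spatial equation. It stays in $L^2(\R_+)$, because $\mathbf B$ is bounded on bounded time intervals. We call $\psi$ the \emph{Weyl solution}. For $k$ in a bounded set, Gronwall's inequality on $[x,x+1]$ gives
\begin{equation}\label{eq:weyl}
[\psi(x,t)]=2y\int_x^\infty|\psi(x',t)|^2dx'\ge cy\,|\psi(x,t)|^2\exp\Big(-2\int_x^{x+1}|r(x',t)|\,dx'\Big).
\end{equation}

The constant potential $r=H$ has the spectral gap $(-H,H)$. Its edges $k_0=\mp H$ correspond to the characteristic speeds $2(U-k_0)=2(U\pm H)$. We call $k_0$ \emph{outgoing} if $k_0<U$. Both edges are outgoing downstream, and only $-H$ is outgoing upstream. The next lemma says that near such an edge, moving forward in time acts like moving backward in space.

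\begin{lemma}\label{lem:step}
One can choose $\ell$, $\tau\ge1$, $0<d\le\min(1,A_+/2)$ and $0<\eta\le1$, depending only on $Q$, so that the following holds on both half-lines. Let $|I|=\tau$ and $\int_{I^1}D\le\eta$. Then the forward propagator of $\psi_t=\mathbf B\psi$ along $\{0\}\times I$ is expansive on the half-disc $|k-k_0|\le d$, $y\ge0$, for each outgoing edge $k_0$.
\end{lemma}
\begin{proof}
First let $r=H$. Then $\mathbf B=\mathbf B_0:=2(k-U)\mathbf L$, as in \cite[\S2.1]{MQ}, and
\[
\partial_t[\psi]=4y\,\psi^*(U-2\Re k+H\sigma_2)\psi.
\]
Choose a unit vector $n$ with $H\sigma_2n=k_0n$, and put $n':=-\sigma_3n$. Then $n'\perp n$ and $H\sigma_2n'=-k_0n'$. At $k=k_0$ we have $\mathbf B_0n=0$ and $\mathbf B_0n'=4\ii k_0(k_0-U)n$. Writing $e^{\tau\mathbf B_0(k_0)/2}v=an+bn'$, we obtain
\[
\partial_y[e^{\tau\mathbf B_0}v]\Big|_{k=k_0}=4\tau\Big\{(U-k_0)|a|^2+\big(U-3k_0+\tfrac43H^2(U-k_0)^3\tau^2\big)|b|^2\Big\}.
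\]
Fix $\tau$ so that this form is positive definite at all three outgoing edges.

By Cauchy's estimates there are $d,\varkappa>0$ with the following property. If a transfer matrix $\boldsymbol\Phi$ is within $\varkappa$ of $e^{\tau\mathbf B_0}$ on $|k-k_0|\le2$, then the form $\partial_y[\boldsymbol\Phi v]$ is positive definite on $|k-k_0|\le d$. Since $[\boldsymbol\Phi v]=[v]$ at $y=0$, the matrix $\boldsymbol\Phi$ is expansive on the half-disc. Multiplying $r$ by a constant phase conjugates $\boldsymbol\Phi$ by a diagonal unitary matrix, which does not affect expansivity.

Now take $q=Q$, so that $r$ is independent of $t$. Up to a constant phase, $(r,r_x)|_{x=0}$ equals $(H,0)$ downstream, and tends to $(H,0)$ upstream as $\ell\to\infty$. Fix $\ell$ so that the resulting propagator is within $\varkappa/2$ of $e^{\tau\mathbf B_0}$.

Finally, suppose that no $\eta$ works. After time translations, we obtain a sequence of counterexamples on one interval $I$ with $\int_{I^1}D_m\to0$. Apply Lemma~\ref{lem:compact} at $x_0=0$ and $x_0=-\ell$. Along a subsequence, $r_m(0,\cdot)$ converges strongly in $L^2(I)$ and $\partial_xr_m(0,\cdot)$ converges weakly, and the limits are the values for $e^{\ii\gamma}Q$. So the matrices $\mathbf B_m$ are uniformly integrable and converge weakly in $L^1(I)$. By Gronwall's inequality and the Arzel\`a--Ascoli theorem, their propagators converge locally uniformly in $k$. They are therefore expansive on the half-discs for large $m$, a contradiction.
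\end{proof}

\subsection{A trace formula and its localization}
Let $R(k):=\sqrt{k^2-H^2}$, with $R\sim k$ at infinity in $y\ge0$. Define the harmonic function $\Psi:=-\frac8{3\pi}\Im R^3$. On the real axis,
\[
\Psi=\frac8{3\pi}|R|^3\mathbf 1_{|k|<H}\ge0,\qquad-\Psi_y=\frac8\pi|kR|\mathbf 1_{|k|>H}\ge0.
\]
Set
\[
\mathcal T[h]:=\int_\R(\Psi h_y-\Psi_yh)\,dk.
\]

For the far field $r=\tilde He^{\ii\vartheta}$, the substitution $\psi=e^{\ii\vartheta\sigma_3/2}\tilde\psi$ makes both Lax equations autonomous. The new temporal matrix is $2(k-U-\nu/2)$ times the new spatial one. The norm of the Weyl solution is therefore proportional to $\exp(-x\Im\tilde R+t\Re\Omega)$, where
\begin{equation}\label{eq:Omega}
\tilde R(k):=\sqrt{(k+\nu/2)^2-\tilde H^2},\qquad\Omega(k):=2\ii(k-U-\nu/2)\tilde R(k).
\end{equation}

\begin{lemma}\label{lem:trace}
We have $\mathcal T[\Re\Omega]=f_\infty$. If $J$ is a bounded open interval and $\mathbf M$ is the spatial transfer matrix on $J$ of a function $p\in C_c^\infty(J)$, then $\mathcal T[\log|M_{22}|]=\int_Je^0[p]\,dx$.
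\end{lemma}
\begin{proof}
Let $G$ be analytic in $y>0$, continuous in $y\ge0$, and locally absolutely continuous on $\R$. Suppose that $G=\ii\sum_{n=-2}^3c_nk^{-n}+O(k^{-4})$ in $y\ge0$, with real $c_n$. On $\R$ we have $\partial_y\Re G=-\partial_k\Im G$. Integration by parts in the gap therefore gives
\[
\mathcal T[\Re G]=\frac8\pi\lim_{L\to\infty}\Re\int_{-L}^LkR(k)G(k)\,dk.
\]
Deform the path to a semicircle. Only the coefficient of $k^{-1}$ contributes to the limit of the real part. Since $kR=k^2-\frac12H^2-\frac18H^4k^{-2}+O(k^{-4})$, we find
\begin{equation}\label{eq:residue}
\mathcal T[\Re G]=8c_3-4H^2c_1-H^4c_{-1}.
\end{equation}

For $G=\Omega$, expansion of \eqref{eq:Omega} gives
\[
c_{-1}=-2U,\qquad c_1=(U+\nu)\tilde H^2,\qquad4c_3=(U+\nu)\nu^2\tilde H^2+(U+2\nu)\tilde H^4.
\]
Then \eqref{eq:residue} equals \eqref{eq:finf}.

For $G=\log M_{22}$ we use the classical expansion \cite{FT}
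\[
\log M_{22}=-\ii k|J|+\frac{\ii}{2k}\int|p|^2-\frac{\ii}{4k^2}\int\Im(\bar pp_x)+\frac{\ii}{8k^3}\int\big(|p_x|^2+|p|^4\big)+O(k^{-4}),\qquad y\ge0.
\]
To recall its derivation, let $\psi=(0,1)^{\mathsf T}$ at the right end of $J$ and put $s=\psi_1/\psi_2$. Then $|s|\le1$, $s_x=p-2\ii ks-\bar ps^2$, and $\log M_{22}=-\int_J(\ii k+\bar ps)$. One expands $s$ in powers of $1/k$. The remainder is bounded uniformly in $y\ge0$ by Gronwall's inequality from right to left. Now \eqref{eq:residue} equals $\int_Je^0[p]$.
\end{proof}

Let $0<2\eps\le d$. The gap of the far field has edges $-\nu/2\mp\tilde H$. We say that the far field is \emph{$\eps$-weak} if each outgoing edge of $(-H,H)$ is displaced by less than $\eps$, and the other edge, if there is one, is not displaced. Downstream this is condition (i) of Theorem~\ref{thm:nohair}. Upstream it means $\tilde\alpha_-=\alpha_-$ and $|\tilde\beta_--\beta_-|<\eps$.

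Fix a smooth function $0\le\zeta_0\le1$ that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Summing over the outgoing edges, put
\[
\zeta(k):=\sum_{k_0}\zeta_0(|k-k_0|/\eps),\qquad\mathcal T_\zeta[h]:=\int_\R\zeta\,(\Psi h_y-\Psi_yh)\,dk.
\]
We will apply $\mathcal T_\zeta$ to $\Re\Omega$ and to the harmonic functions of Lemma~\ref{lem:exp}. Their gradients have at worst inverse square root singularities on $\R$. Since $\zeta_y=0$ on $\R$, Green's formula gives
\begin{equation}\label{eq:green}
\mathcal T_\zeta[h]=\iint_{y>0}h\,\Delta(\zeta\Psi),\qquad\text{and moreover}\qquad\iint_{y>0}|\Delta(\zeta\Psi)|\log\frac2y\le C\eps.
\end{equation}
For the inequality, note that $\Delta(\zeta\Psi)=2\nabla\zeta\cdot\nabla\Psi+\Psi\Delta\zeta$ is $O(\eps^{-1/2})$ and is supported in half-discs of radius $2\eps$. So the integral is $O(\eps^{3/2}\log(2/\eps))$.

\begin{lemma}\label{lem:localtrace}
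Suppose that the far field is $\eps$-weak. Then $\mathcal T_\zeta[\Re\Omega]=f_\infty$. If $p\in H^1_0(J)$ has spatial transfer matrix $\mathbf M$ on $J$, then
\begin{equation}\label{eq:localtrace}
0\le\int_Je^0[p]\,dx-\mathcal T_\zeta[\log|M_{22}|]\le C_0\int_J\tilde e[p]\,dx,
\end{equation}
with $C_0$ independent of $p$ and $J$.
\end{lemma}
\begin{proof}
The two gaps coincide on the support of $1-\zeta$. On the real axis, $\Omega$ is real in the gap of the far field and imaginary outside it. Hence $(\mathcal T-\mathcal T_\zeta)[\Re\Omega]=0$.

All terms of \eqref{eq:localtrace} are continuous on $H^1_0(J)$, so we may take $p\in C_c^\infty(J)$. Let $h=\log|M_{22}|$. By Lemma~\ref{lem:trace}, the middle expression is $\int(1-\zeta)(\Psi h_y-\Psi_yh)$, which is nonnegative by Lemma~\ref{lem:exp}. Put $\tilde\Psi:=-\frac8{3\pi}\Im\tilde R^3$. Lemma~\ref{lem:trace}, applied to $pe^{-\ii\nu x}$ with $\tilde H$ in place of $H$, gives
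\[
\int_J\tilde e[p]\,dx=\int_\R(\tilde\Psi h_y-\tilde\Psi_yh)\,dk.
\]
On the real support of $1-\zeta$ we have $\Psi\le C_0\tilde\Psi$ and $-\Psi_y\le-C_0\tilde\Psi_y$. Indeed, this closed set avoids the outgoing edges of both gaps, and the weights are comparable at a common edge and at infinity. The upper bound follows.
\end{proof}

\section{Long-Time Analysis of $q(x,t)$}\label{sec:long}
\subsection{Lower bounds for the outflow}
In this subsection $q$ is regular, and $Y(T):=\int_{-1}^TD\,dt$.

\begin{proposition}\label{prop:weak}
If the far field on a half-line is $\eps$-weak, then for all $T>0$
\[
\mathcal F(T)\ge-C_0-C\eps Y(T)-C(1+Y(T+1))^{1/2}-C\int_0^1|r(x,T)|^3\,dx.
\]
Here $C$ is independent of $\eps$ and of the solution.
\end{proposition}
\begin{proof}
Let $k$ range over the support of $\zeta$ in $y>0$, and let $\psi$ be the Weyl solution. We follow $\log|\psi|$ around the rectangle $[0,X]\times[0,T]$.

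\emph{The side $x=0$.} Divide $[0,T]$ into consecutive steps of length $\tau$, the last of which may be shorter. Call a step $I$ \emph{good} if it is not one of the last two and $\int_{I^1}D\le\eta$. Call the other steps \emph{bad}. Except for the last two steps, the intervals $I^1$ lie in $[-1,T]$ and have bounded overlap. Hence
\begin{equation}\label{eq:bad}
\mathcal B:=\sum_{I\text{ bad}}B(I)^{1/2}\le CY(T)+2(1+Y(T+1))^{1/2}.
\end{equation}

Let $I=[t_1,t_2]$ be bad. By \eqref{eq:lax},
\[
|\partial_x\log|\psi||\le C+|r|,\qquad|\partial_t\log|\psi||\le C(1+|r|^2+|r_x|).
\]
Integrate along the path $(0,t_1)\to(x,t_1)\to(x,t_2)\to(0,t_2)$, and average over $x\in[0,1]$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:local} show that $\log|\psi(0,t)|$ changes by at most $CB(I)^{1/2}$ in absolute value across $I$.

Group the good steps into maximal runs, and let $\boldsymbol\Phi^n$ be the propagator along $x=0$ over the $n$th run. It is expansive by Lemma~\ref{lem:step}. At the start of a run, \eqref{eq:weyl} and Lemma~\ref{lem:local} give $[\psi]\ge cy|\psi|^2$ at $x=0$. By \eqref{eq:cone}, the change of $\log|\psi(0,t)|$ over the run is $\log|\Phi^n_{22}|+O(\log(2/y))$. Each run is followed by a bad step, so there are at most $\mathcal B$ runs. Thus
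\begin{equation}\label{eq:left}
\Big|\log\frac{|\psi(0,T)|}{|\psi(0,0)|}-\sum_n\log|\Phi^n_{22}|\Big|\le C\mathcal B\log\frac2y.
\end{equation}

\emph{The side $x=X$.} Put
\[
\mathcal E_X(k):=\log\frac{|\psi(X,T)|}{|\psi(X,0)|}-T\Re\Omega(k).
\]
For the given solution and the given $T$, this is bounded uniformly in $X$ and $k$. We claim that $\mathcal E_X(k)\to0$ for each $k$ as $X\to\infty$. Indeed, along subsequences, $\psi(X+x,t)/|\psi(X,0)|$ converges locally uniformly to a solution of the Lax pair of the far-field plane wave. By \eqref{eq:weyl} and Fatou's lemma, the limit is square integrable in $x$. It is therefore the Weyl solution described by \eqref{eq:Omega}, which proves the claim.

\emph{The sides $t=0$ and $t=T$.} Set $x_0:=0$, and choose $x_T\in[0,1]$ with $|r(x_T,T)|^3\le\int_0^1|r(x,T)|^3dx$. For $t\in\{0,T\}$, restrict $r(\cdot,t)$ to $[x_t,X]$. At each endpoint, continue it linearly to zero over a length $(1+|r|)^{-1}$, where $r$ is the endpoint value. This gives $p^t\in H^1_0(J_t)$, with spatial transfer matrix $\mathbf M^t$. Each added piece has $L^1$ norm at most $1$. It contributes at most $C(1+|r|^3)$ to $\int e^0$, and at most $C_0(1+|r|^3)$ to $\int\tilde e$. Take $X$ so large that $|r|\le\tilde H+1$ on $[X,\infty)\times[0,T]$.

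Apply the lower bound in \eqref{eq:localtrace} to $p^T$ and the upper bound to $p^0$. Since $\int\tilde e[p^0]\le C_0$, we get
\begin{multline}\label{eq:reduce}
Tf_\infty+\int_0^X\big(e^0[r(\cdot,T)]-e^0[r(\cdot,0)]\big)\,dx\\
\ge\mathcal T_\zeta\big[\log|M^T_{22}|-\log|M^0_{22}|+T\Re\Omega\big]-C_0-C\int_0^1|r(x,T)|^3dx.
\end{multline}
The logarithm of $\|\mathbf M^t\|$ differs by at most $C+\int_0^1|r(x,t)|\,dx$ from that of the norm of the spatial transfer matrix of $r(\cdot,t)$ on $[0,X]$. The latter matrix maps $\psi(X,t)$ to $\psi(0,t)$. So \eqref{eq:cone} and \eqref{eq:weyl} at $x=X$ give
\begin{equation}\label{eq:top}
\Big|\log|M^t_{22}|-\log\frac{|\psi(0,t)|}{|\psi(X,t)|}\Big|\le C_0\log\frac2y+\int_0^1|r(x,t)|\,dx.
\end{equation}
The last integral is at most $C_0$ for $t=0$. For $t=T$ it is at most $C\mathcal B$, because the last step is bad.

\emph{Conclusion.} Consider the harmonic function
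\[
h:=\log|M^T_{22}|-\log|M^0_{22}|+T\Re\Omega-\sum_n\log|\Phi^n_{22}|.
\]
By \eqref{eq:left} and \eqref{eq:top}, $|h|\le(C_0+C\mathcal B)\log(2/y)+|\mathcal E_X|$. Then \eqref{eq:green} and dominated convergence give
\[
\limsup_{X\to\infty}|\mathcal T_\zeta[h]|\le C_0+C\eps\mathcal B.
\]
By Lemma~\ref{lem:exp}, $\mathcal T_\zeta[\log|\Phi^n_{22}|]\ge0$ for each $n$. So the first term on the right of \eqref{eq:reduce} is at least $\mathcal T_\zeta[h]$. It remains to use \eqref{eq:bad}.
\end{proof}

For rarefaction waves neither smallness nor the Lax pair is needed.

\begin{proposition}\label{prop:rare}
We have $\mathcal F_-(T)\ge-C_0$ if $\tilde\alpha_-=\alpha_-$ and $\tilde\beta_-\le\beta_-$. We have $\mathcal F_+(T)\ge-C_0$ under condition \textup{(ii)} or \textup{(iii)} of Theorem~\ref{thm:nohair}.
\end{proposition}
\begin{proof}
The function $p:=re^{\ii(Ux-(U^2+2H^2)t)}$ solves \eqref{eq:GP} with $V=0$ on $x>0$. Let
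\[
n:=|p|^2,\qquad P:=\Im(\bar pp_x),\qquad\Pi:=2|p_x|^2+n^2-\tfrac12n_{xx},
\]
so that $n_t+2P_x=0$ and $P_t+\Pi_x=0$. Given real $C^2$ functions $v,m$ of $(x,t)$, write $\nabla_vp:=p_x-\ii vp$ and
\[
\begin{aligned}
g&:=-2vP+(v^2-2m)n+m^2=|\nabla_vp|^2+(n-m)^2-|p_x|^2-n^2,\\
\Gamma&:=-2v\Pi+2(v^2-2m)P+2m^2v-v_xn_x.
\end{aligned}
\]
With $S_1:=m_t+2(mv)_x$ and $S_2:=v_t+2vv_x+2m_x$, the two conservation laws give
\begin{equation}\label{eq:modulated}
g_t+\Gamma_x=-v_x\big[4|\nabla_vp|^2+2(n-m)^2\big]-2v_{xx}\Re(\bar p\nabla_vp)-2S_2\Im(\bar p\nabla_vp)-2S_1(n-m).
\end{equation}

We now choose $(v,m)$ to be a smoothed rarefaction. Let
\[
a_0:=\tfrac12U+H,\quad b_0:=\tfrac12U-H,\quad a_1:=\tfrac12(U+\nu)+\tilde H,\quad b_1:=\tfrac12(U+\nu)-\tilde H.
\]
In case (iii) the value of $\nu$ is immaterial, and we choose it so that $a_1=b_1=a_0$. Consider the intervals of speeds
\[
\Sigma_b:=[a_0+3b_0,\,a_0+3b_1],\qquad\Sigma_a:=[3a_0+b_1,\,3a_1+b_1].
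\]
Under our hypotheses, those which are not single points are disjoint and lie in $(0,\infty)$.

For each interval, let $\Theta_\kappa$ be the nearest-point projection of $\R$ onto it, mollified at scale $\kappa$ with a probability density proportional to $(1-\xi^2)_+^4$. Set $s:=t+t_1$, $\kappa:=s^{-2/3}$ and $\mathsf c:=\Theta_\kappa(x/s)$. This defines two functions $\mathsf c_a$ and $\mathsf c_b$. Fix $t_1\ge1$ so large that, for all $t\ge0$, their $x$-derivatives have disjoint supports in $x>0$. Put
\[
a:=\tfrac13(\mathsf c_a-b_1),\qquad b:=\tfrac13(\mathsf c_b-a_0),\qquad v:=a+b,\qquad m:=\tfrac14(a-b)^2.
\]
Then $(v,m)=(U,H^2)$ near $x=0$, and $(v,m)=(U+\nu,\tilde H^2)$ for large $x$.

The residuals $S_1,S_2$ are combinations, with bounded coefficients, of $a_t+(3a+b)a_x$ and $b_t+(a+3b)b_x$. Within each wave, therefore, $v_x=\mathsf c_x/3\ge0$ and $|S_1|+|S_2|\le C_0|\mathsf c_t+\mathsf c\mathsf c_x|$. We have $|\partial_\kappa\Theta_\kappa|\le\Theta_\kappa'$, and $|\Theta_\kappa(\xi)-\xi|\le2\kappa$ wherever $\Theta_\kappa'(\xi)\ne0$. Hence $|\mathsf c_t+\mathsf c\mathsf c_x|\le3\kappa\mathsf c_x$. The choice of mollifier gives
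\[
\int\frac{\mathsf c_{xx}^2}{\mathsf c_x}\,dx\le\frac{C_0}{s^2\kappa},\qquad\int\frac{\mathsf c_{xx}^4}{\mathsf c_x^3}\,dx\le\frac{C_0}{s^4\kappa^3}.
\]
Where $v_x=0$, the right side of \eqref{eq:modulated} vanishes. Elsewhere put $\omega:=(|v_{xx}|+|S_1|+|S_2|)/v_x$. By Young's inequality and $n\le m+|n-m|$, that right side is at most $C_0v_x(\omega^2+\omega^4)$. The integral of this bound in $x$ is $O(s^{-4/3})$, which is integrable in time.

Let $g^0,\Gamma^0$ correspond to the constants $(v,m)=(U,H^2)$, so that $g^0_t+\Gamma^0_x=0$. Then
\[
g-g^0=|\nabla_vp|^2+(n-m)^2-e^0[r].
\]
The difference $\Gamma-\Gamma^0$ vanishes near $x=0$. At $x=X\to\infty$ it tends to $-f_\infty$, as one sees by inserting the plane wave. Integration over $[0,X]\times[0,T]$ now gives
\[
\mathcal F(T)\ge-C_0-\int_0^\infty\big(|\nabla_vp|^2+(n-m)^2\big)\Big|_{t=0}dx\ge-C_0.\qedhere
\]
\end{proof}

\subsection{From finite dissipation to convergence}
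The function $D$ sees only $x<0$. To identify the limit downstream we use the Borg--Marchenko theorem for Dirac systems, in the following form. \emph{If $r$ is locally integrable on $[0,\infty)$ and $\psi$ is the square integrable solution of $\psi_x=\mathbf L\psi$, then $\psi_1(0)/\psi_2(0)$ is analytic for $\Im k>0$ and determines $r$ almost everywhere.} This follows from \cite[Theorem~1.2]{CG} with $m=1$, after a constant unitary change of basis.

\begin{proposition}\label{prop:conv}
If a solution of \eqref{eq:GP}--\eqref{eq:data} satisfies $\int_0^\infty D\,dt<\infty$, then it converges locally to $Q$.
\end{proposition}
\begin{proof}
Let $t_m\to\infty$. It suffices to show that a subsequence of $w(\cdot,t_m+\cdot)$ tends to a unimodular constant in $C([0,1];L^2_\loc)\cap L^2(0,1;H^1_\loc)$. We may then take $\gamma(t)=\arg\int_{-1}^0w(x,t)\,dx$.

By Proposition~\ref{prop:cauchy}, we may replace these translates by regular solutions $w_m$ of \eqref{eq:w} that are as close to them as we wish on $|t|\le t_m/2$. In particular we can arrange that $\int_{|t|\le t_m/2}D_m\to0$. Lemma~\ref{lem:compact} and a diagonal argument give a limit on $\R^2$ that is a unimodular constant for $x\le0$. Let $r_m\to r$ be the corresponding downstream functions. After a constant phase rotation, $r_m(0,\cdot)\to H$ strongly and $\partial_xr_m(0,\cdot)\to0$ weakly in $L^2_\loc(\R)$.

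Take $k$ near $0$ with $y>0$. Then $\Omega_0:=2\ii(k-U)R(k)$ is near $2UH>0$. For the constant potential $H$, let $v_\pm$ be eigenvectors of $\mathbf L$ with eigenvalues $\pm\ii R$. They are eigenvectors of $\mathbf B_0$ with eigenvalues $\pm\Omega_0$. We have $[v_-]<0$, because $e^{-\ii Rx}v_-$ tends to zero at $-\infty$ and $\partial_x[\psi]<0$.

Fix $t_0$, and normalize the Weyl solutions by $|\psi_m(0,t_0)|=1$. Along a subsequence, $\psi_m(0,t_0)\to v$. As in Lemma~\ref{lem:step}, $\psi_m(0,t_0+t)\to e^{t\mathbf B_0}v$ for every $t$. Hence $[e^{t\mathbf B_0}v]\ge0$ for all $t\in\R$. A nonzero $v_-$ component would dominate as $t\to-\infty$, so $v$ is a multiple of $v_+$.

By \eqref{eq:weyl} and Fatou's lemma, the solution of the spatial equation with potential $r(\cdot,t_0)$ and initial value $v$ is square integrable. Thus $r(\cdot,t_0)$ and $H$ give the same ratio $\psi_1(0)/\psi_2(0)$ on an open set of $k$. The Borg--Marchenko theorem gives $r(\cdot,t_0)=H$. The limit of $w_m$ is therefore the same constant everywhere, and the last statement of Lemma~\ref{lem:compact} gives convergence of the derivatives.
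\end{proof}

\subsection{Proof of Theorem~\ref{thm:stability}}
Here $E$ is finite and $f_\infty=0$ on both sides. For regular solutions the energy inequality follows by integrating \eqref{eq:energy}. It extends to all solutions by continuous dependence. Since $|w|\to1$ at infinity,
\[
\tfrac13(|w|-1)^2(|w|+2)\le\int_\R\big||w|^2-1\big|\,|w_x|\,dx\le CE(t).
\]
This gives the $L^\infty$ bound. Proposition~\ref{prop:conv} gives local convergence. It is locally uniform because $w(t)$ is bounded in $H^1_\loc$.

\subsection{Proof of Theorem~\ref{thm:nohair}}
Suppose first that $q$ is regular. On each half-line, Proposition~\ref{prop:weak} or Proposition~\ref{prop:rare} applies. Together with \eqref{eq:balance} and $Y(0)\le C_0$, they give
\[
2Y(T)\le C_0+C_*\eps Y(T)+C(1+Y(T+1))^{1/2}+C(1+D(T))^{3/4}+C\int_{-\ell-1}^1|w(x,T)|^3dx,
\]
where $C_*$ depends only on $Q$. Choose $\eps:=\min(d/2,1/C_*)$. For $S\ge0$, integrate over $T\in[S,S+1]$. The monotonicity of $Y$, H\"older's inequality and Lemma~\ref{lem:local} give
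\[
1+Y(S)\le C_0\big(1+Y(S+2)\big)^{3/4}.
\]
We may assume $C_0\ge1$. Iterating $N$ times, we get
\[
\log(1+Y(S))\le4\log C_0+(3/4)^N\log(1+Y(S+2N)).
\]
By Proposition~\ref{prop:cauchy} the last logarithm is $O(N)$. Hence $Y(S)\le C_0^4$ for all $S$. This bound is uniform on bounded sets of data $z(0)\in H^1$, so by continuous dependence it holds for every solution. Proposition~\ref{prop:conv} completes the proof.

\subsection{Proof of Corollaries~\ref{cor:open} and \ref{cor:formation}}
For Corollary~\ref{cor:open}, we apply Theorem~\ref{thm:nohair} to $Q_{a'}$ with $a'=\tilde\alpha_-$. The far field of $Q_{a'}$ is continuous in $a'$, so we need only check that one $\eps$ works for all $a'$ near $a$. The number $\eps$ is determined by $H$, $U$, the constants in Lemma~\ref{lem:local}, and $\ell,\tau,d,\eta$.

By the formulas in \S\ref{sec:flows}, the functions $\rho,1/\rho,\rho',u$ are bounded uniformly for $a'$ near $a$, and $u'$ is uniformly positive on compact subsets of $x<0$. Nothing else about $Q$ is used in Appendix~\ref{app:local}. Hence Lemma~\ref{lem:local} is uniform, and Lemma~\ref{lem:compact} remains true if $q_m$ is measured against $Q_{a_m}$ with $a_m\to a$. In the last paragraph of the proof of Lemma~\ref{lem:step}, the propagators for such a sequence still converge to those of $e^{\ii\gamma}Q_a$. So that lemma holds for all $a'$ near $a$, with the $\ell$ and $\tau$ of $Q_a$, half its $d$, and a common $\eta$. This proves Corollary~\ref{cor:open}.

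In Corollary~\ref{cor:formation} we have $\tilde\alpha_-=a$, $\tilde\beta_-=-a$ and $\tilde A_+=0$. For $Q_a$ we have $\alpha_-=a$ and $\beta_-=u_--a>-a$. Theorem~\ref{thm:nohair} therefore applies with condition (iii).

\section{Concluding Remarks}
\begin{remark}\label{rem:scope}
Strict decrease of the density is what makes $D$ control both density and velocity. Our theorems do not cover the flat-profile flows of \cite{LRCP,MPZ}, where the density is constant and the horizon is produced by a variable coupling constant. Nor do they cover nonmonotone profiles. The simulations in \cite{MPZ} indicate that some flows with a soliton attached to the horizon are unstable.
\end{remark}

\begin{remark}
The number $\eps$ comes from a compactness argument and is not explicit. We expect some restriction on the shocks to be necessary, since in modulation theory a strong dispersive shock need not detach from the obstacle. The sharp range of far fields remains open, as do the rate of convergence and the asymptotic form of the emitted waves.
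\end{remark}

\appendix
\section{Proof of Proposition~\ref{prop:cauchy}}\label{app:cauchy}
The function $z$ solves
\[
\ii z_t-\mathcal Hz=2|q^\infty+z|^2(q^\infty+z)-2|q^\infty|^2q^\infty+\varphi,
\]
where $\varphi$ is smooth and has fixed compact support in $x$. The group $e^{-\ii t\mathcal H}$ is bounded on $H^1$, and the right side is locally Lipschitz on $H^1$. The contraction principle gives a unique local solution. It depends continuously on the data and continues as long as its $H^1$ norm is bounded.

On bounded subsets of $H^1$, the right side is Lipschitz from $(z,t)\in L^2\times\R$ to $L^2$. If $z(0)$ is in the domain of $\mathcal H$, then $\|z(s)-z(0)\|_{L^2}=O(s)$. Gronwall's inequality gives $\|z(t+s)-z(t)\|_{L^2}=O(s)$, locally uniformly in $t$. Hence $z_t$ and $\mathcal Hz$ are locally bounded in $L^2$.

It remains to bound such solutions in terms of $\|z(0)\|_{H^1}$, since the general case then follows by density. Fix $L>\ell+1$. Choose smooth real functions $b_1,b_2,b_3$ that vanish near $[-\ell,0]$ and, for $\pm x\ge L$, equal $\tilde u_\pm$, $\tilde u_\pm^2-2\tilde A_\pm^2-V_\pm$ and $\tilde A_\pm^4$ respectively. Set
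\[
\mathcal K:=\Lambda|q(0,t)|^2+\int_\R\big(|q_x|^2+|q|^4+W|q|^2-2b_1\Im(\bar qq_x)+b_2|q|^2+b_3\big)\,dx.
\]
For $\pm x\ge L$ the integrand is $|q_x-\ii\tilde u_\pm q|^2+(|q|^2-\tilde A_\pm^2)^2$. So $\mathcal K+C_0$ controls the integrals of these two densities, and also $\sup_x\int_x^{x+1}(|q_x|^2+|q|^4)$.

Differentiate $\mathcal K$ using the local conservation laws for energy and mass, and the one for momentum on the support of $b_1$, where $V$ is locally constant. What remains is a constant flux from infinity, together with integrals of $|q_x|^2$, $|q|^4$, $|q|^2$ and $\Im(\bar qq_x)$ against derivatives of $b_1$ and $b_2$. Thus $|\mathcal K'|\le C_0(\mathcal K+C_0)$, and $\mathcal K\le C_0e^{C_0|t|}$. This bounds $D(t)$ as claimed, and it bounds $\|q(t)\|_{L^\infty}$. Gronwall's inequality then bounds $\|z(t)\|_{L^2}$ on bounded time intervals. Finally, $z_x=(q_x-\ii\tilde u_\pm q)+\ii\tilde u_\pm z$ near $\pm\infty$, so $\|z(t)\|_{H^1}$ is bounded on those intervals too.

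\section{Proof of Lemmas~\ref{lem:local} and \ref{lem:compact}}\label{app:local}
Any sufficiently regular solution of $\ii w_t+w_{xx}=F$ satisfies
\begin{equation}\label{eq:momentum}
\partial_t\Im(\bar ww_x)+\partial_x\Big(2|w_x|^2-\tfrac12(|w|^2)_{xx}+\Re(\bar wF)\Big)=2\Re(\bar w_xF).
\end{equation}
We use this identity to carry information in the $x$ direction. The choice of a high power of a cutoff as weight follows the test function method \cite{MiPo}.

\subsection*{Proof of Lemma~\ref{lem:local}}
On compact subsets of $x<0$ we have $\int(|w_x|^2+|w|^4)\,dx\le C(1+D)$. To cross the origin, fix $t_0\in I$ and put
\[
\phi:=\chi(x)h^N,\qquad h:=\Big(K+2-x+3(K+4)\big[\tfrac9{16}-(t-t_0)^2\big]\Big)_+.
\]
Here $N\ge5$, and $\chi\ge0$ is smooth, equal to $0$ for $x\le-2$ and to $1$ for $x\ge-1$. Then $\phi$ has compact support in $|t-t_0|<1$. Also $h\ge1$ when $x\le K+1$ and $|t-t_0|\le3/4$. For $x\ge-1$, the weight $\omega:=-\phi_x=Nh^{N-1}$ satisfies
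\begin{equation}\label{eq:weight}
\phi\le C\omega/N,\qquad|\phi_t|\le C\omega,\qquad|\phi_{xx}|^4\le C_N\omega^3,
\end{equation}
with $C$ independent of $N$.

Write $F=2\rho|w|^2w+F_1$, where $|F_1|\le C(|w|+|w_x|)$. Testing \eqref{eq:momentum} with $\phi$ gives
\begin{multline*}
-\iint\phi_x\big(2|w_x|^2+\rho|w|^4\big)\\
=\iint\Big\{\phi_t\Im(\bar ww_x)+\phi_{xx}\Re(\bar ww_x)+\phi_x\Re(\bar wF_1)+\phi\big(2\Re(\bar w_xF_1)-\rho'|w|^4\big)\Big\}.
\end{multline*}
The strip $-2\le x\le-1$ contributes at most $C_NB(I)$ in absolute value to either side. In $x\ge-1$, fix $N$ so large that the term with the factor $\phi$ is at most a quarter of the left side, plus a constant. The other three terms are at most $C(\omega+|\phi_{xx}|)|w|(|w|+|w_x|)$. By \eqref{eq:weight} and Young's inequality, they contribute at most another quarter, plus a constant.

Hence the integral of $|w_x|^2+|w|^4$ over $|x|\le K+1$, $|t-t_0|\le3/4$ is at most $CB(I)$. The bound on the mass for $|t-t_0|\le1/2$ follows by testing $\partial_t|q|^2+2\partial_x\Im(\bar qq_x)=0$ with a cutoff. Finitely many choices of $t_0$ cover $I^{1/2}$.\qed

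\subsection*{Proof of Lemma~\ref{lem:compact}}
All spatial norms below are local. By Lemma~\ref{lem:local}, $w_m$ is bounded in $L^\infty_tL^2_x\cap L^2_tH^1_x$ on $I^{1/2}$. The inequality
\begin{equation}\label{eq:GN}
\|v\|_{L^6_{t,x}}^6\le C\|v\|_{L^\infty_tL^2_x}^4\|v\|_{L^2_tH^1_x}^2
\end{equation}
shows that $F_m$ is bounded in $L^2_{t,x}$. So $\partial_tw_m$ is bounded in $L^2_tH^{-1}_x$, and the Aubin--Lions lemma gives a subsequence that converges in $L^2_tC_x$.

Let $\chi(x,t)$ be a smooth cutoff with compact support in the interior of $\R\times I^{1/2}$. For $v=w_m-w_n$,
\[
\Big|\frac d{dt}\|\chi v\|_{L^2}^2\Big|\le C\|v\|_{L^2}\big(\|v\|_{H^1}+\|F_m-F_n\|_{L^2}\big).
\]
The right side tends to zero in $L^1_t$, which gives convergence in $C(I;L^2_\loc)$. Since $\int D_m\to0$, the limit satisfies $w_x=0$ and $|w|=1$ for $x<0$. By \eqref{eq:w} it also satisfies $w_t=0$ there. So it equals a constant $e^{\ii\gamma}$ for $x\le0$.

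For the traces we use the smoothing estimate of \cite{KPV}, whose proof is short in this setting. The function $v=\chi w_m$ has compact support and solves $\ii v_t+v_{xx}=G$, with $G$ bounded in $L^2_{t,x}$. Its Fourier transform in time solves $\hat v_{xx}+\omega\hat v=\hat G$, where $\omega$ now denotes the frequency. With $\Im\sqrt\omega\ge0$,
\[
\hat v_x(x,\omega)=\frac12\int\operatorname{sgn}(x-x')e^{\ii\sqrt\omega|x-x'|}\hat G(x',\omega)\,dx'.
\]
By Plancherel's theorem, $\partial_xw_m(x_0,\cdot)$ is bounded in $L^2(I)$.

For a test function $\varphi(t)$ supported inside $I$, put $g_m(x):=\int\varphi\,\partial_xw_m\,dt$. Then $g_m'=\int(\varphi F_m+\ii\varphi'w_m)\,dt$ is bounded in $L^2_\loc(\R)$, so the $g_m$ are locally equicontinuous. They tend to zero in $L^2_\loc(-\infty,0)$, and hence at every $x_0\le0$. This proves the weak convergence of the traces.

Finally, suppose that $v_m:=w_m-e^{\ii\gamma}\to0$ in $C(I;L^2_\loc(\R))$. By \eqref{eq:GN}, $(|w_m|^2-1)w_m\to0$ in $L^2_{t,x}$. Apply \eqref{eq:momentum} to $v_m$, with the same $\phi$ and with $t_0\in J$. Terms containing an undifferentiated $v_m$ tend to zero, and so does the contribution of $-2\le x\le-1$. We are left with
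\[
-2\iint_{x\ge-1}\phi_x|\partial_xv_m|^2\le C\iint_{x\ge-1}\phi\,|\partial_xv_m|^2+o(1).
\]
For large $N$, \eqref{eq:weight} allows the first term on the right to be absorbed. Hence $\partial_xv_m\to0$ in $L^2((-K,K)\times J)$.\qed

\begin{thebibliography}{99}
\bibitem{BCGJ} C. Barcel\'o, A. Cano, L. J. Garay, and G. Jannes, Stability analysis of sonic horizons in Bose--Einstein condensates, \emph{Phys. Rev. D} \textbf{74} (2006); arXiv:gr-qc/0603089.
\bibitem{BGS} F. B\'ethuel, P. Gravejat, and D. Smets, Asymptotic stability in the energy space for dark solitons of the Gross--Pitaevskii equation, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{48} (2015).
\bibitem{CC} G.-Q. Chen and J. Chen, Stability of rarefaction waves and vacuum states for the multidimensional Euler equations, \emph{J. Hyperbolic Differ. Equ.} \textbf{4} (2007).
\bibitem{CG} S. Clark and F. Gesztesy, Weyl--Titchmarsh $M$-function asymptotics, local uniqueness results, trace formulas, and Borg-type theorems for Dirac operators, \emph{Trans. Amer. Math. Soc.} \textbf{354} (2002); arXiv:math/0102040.
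\bibitem{Dafermos} C. M. Dafermos, The second law of thermodynamics and stability, \emph{Arch. Rational Mech. Anal.} \textbf{70} (1979).
\bibitem{DK} P. Deift and R. Killip, On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials, \emph{Comm. Math. Phys.} \textbf{203} (1999).
\bibitem{dN} J. R. M. de Nova, D. Gu\'ery-Odelin, F. Sols, and I. Zapata, Birth of a quasi-stationary black hole in an outcoupled Bose--Einstein condensate, arXiv:1407.7469.
\bibitem{DiPerna} R. J. DiPerna, Uniqueness of solutions to hyperbolic conservation laws, \emph{Indiana Univ. Math. J.} \textbf{28} (1979).
\bibitem{FT} L. D. Faddeev and L. A. Takhtajan, \emph{Hamiltonian Methods in the Theory of Solitons}, Springer, 1987.
\bibitem{FIS} A. S. Fokas, A. R. Its, and L.-Y. Sung, The nonlinear Schr\"odinger equation on the half-line, \emph{Nonlinearity} \textbf{18} (2005).
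\bibitem{Garay} L. J. Garay, J. R. Anglin, J. I. Cirac, and P. Zoller, Sonic analog of gravitational black holes in Bose--Einstein condensates, \emph{Phys. Rev. Lett.} \textbf{85} (2000), 4643.
\bibitem{ILR} I. Ianni, S. Le Coz, and J. Royer, On the Cauchy problem and the black solitons of a singularly perturbed Gross--Pitaevskii equation, arXiv:1506.03761.
\bibitem{Jenkins} R. Jenkins, Regularization of a sharp shock by the defocusing nonlinear Schr\"odinger equation, \emph{Nonlinearity} \textbf{28} (2015), 2131.
\bibitem{KP} A. M. Kamchatnov and N. Pavloff, Generation of dispersive shock waves by the flow of a Bose--Einstein condensate past a narrow obstacle, \emph{Phys. Rev. A} \textbf{85} (2012).
\bibitem{KPV} C. E. Kenig, G. Ponce, and L. Vega, Small solutions to nonlinear Schr\"odinger equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{10} (1993).
\bibitem{Killip} R. Killip, Perturbations of one-dimensional Schr\"odinger operators preserving the absolutely continuous spectrum, \emph{Int. Math. Res. Not.} (2002).
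\bibitem{LRCP} P.-\'E. Larr\'e, A. Recati, I. Carusotto, and N. Pavloff, Quantum fluctuations around black hole horizons in Bose--Einstein condensates, \emph{Phys. Rev. A} \textbf{85} (2012); arXiv:1110.4464.
\bibitem{LM} L. Lassoued and P. Mironescu, Ginzburg--Landau type energy with discontinuous constraint, \emph{J. Anal. Math.} \textbf{77} (1999).
\bibitem{LZ} F. Lin and P. Zhang, Semiclassical limit of the Gross--Pitaevskii equation in an exterior domain, \emph{Arch. Ration. Mech. Anal.} \textbf{179} (2006).
\bibitem{MP} F. Michel and R. Parentani, Nonlinear effects in time-dependent transonic flows: an analysis of analog black hole stability, arXiv:1502.04679.
\bibitem{MPZ} F. Michel, R. Parentani, and R. Zegers, No hair theorems for analogue black holes, \emph{Phys. Rev. D} \textbf{93} (2016); arXiv:1511.05289.
\bibitem{MQ} P. D. Miller and Z. Qin, Initial-boundary value problems for the defocusing nonlinear Schr\"odinger equation in the semiclassical limit, \emph{Stud. Appl. Math.} \textbf{134} (2015); arXiv:1406.7797.
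\bibitem{MiPo} E. Mitidieri and S. I. Pohozaev, A priori estimates and blow-up of solutions to nonlinear partial differential equations and inequalities, \emph{Proc. Steklov Inst. Math.} \textbf{234} (2001).
\bibitem{OS} M. Ohnawa and M. Suzuki, Asymptotic stability of transonic steady nozzle flows, arXiv:2610.33951.
\bibitem{Potapov} V. P. Potapov, The multiplicative structure of $J$-contractive matrix functions, \emph{Trudy Moskov. Mat. Obshch.} \textbf{4} (1955).
\bibitem{Steinhauer} J. Steinhauer, Observation of quantum Hawking radiation and its entanglement in an analogue black hole, \emph{Nature Phys.} \textbf{12} (2016), 959.
\bibitem{Unruh} W. G. Unruh, Experimental black-hole evaporation?, \emph{Phys. Rev. Lett.} \textbf{46} (1981), 1351.
\bibitem{WY} D.-S. Wang and P. Yan, Rigorous asymptotic analysis for the Riemann problem of the defocusing nonlinear Schr\"odinger hydrodynamics, arXiv:2305.12968.
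\end{thebibliography}
\end{document}
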